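# Vanishing of the anticyclotomic μ-invariant of imaginary quadratic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Iwasawa's $\mu$-invariant vanishes for the anticyclotomic $\mathbb Z_p$-extension of every imaginary quadratic field $k$, for every prime $p$. We determine exactly which abelian extensions of $k$ have positive anticyclotomic $\mu$-invariant. We also prove that the two-variable $\mu$-invariant vanishes for every abelian extension of $k$. The proof reduces elliptic units modulo a supersingular prime and applies Ratner's theorem.

## 1. Introduction

Let $k\subset\mathbb C$ be an imaginary quadratic field with ring of integers $\mathfrak o$ and discriminant $D$. Let $p$ be any prime, including $2$. Write $k_\infty=\bigcup k_n$ for the anticyclotomic $\mathbb Z_p$-extension, $\Gamma$ for its Galois group, and $\tilde k$ for the $\mathbb Z_p^2$-extension of $k$.

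In any $\mathbb Z_p$-extension, the $p$-class group of the $n$-th layer has order $p^{\mu p^n+\lambda n+\nu}$ for large $n$. One has $\mu=0$ if and only if the ranks of these groups are bounded [Wa, §13.3].

Call a prime $v$ of $k$ *nonsplit* if $v\nmid p$ and $\bar v=v$. Nonsplit primes split completely in $k_\infty$. All other primes are finitely decomposed.

### Previous results

Kundu and Washington [KW] conjectured that $\mu(k_\infty/k)=0$ when $p$ does not split in $k$. Gras [Gr] predicts this for every decomposition of $p$, as part of his conjecture on capitulation in $k_\infty$. The following was known.

- One has $\mu=0$ for the cyclotomic $\mathbb Z_p$-extension (Ferrero–Washington [FW]). For split $p$, the same holds for the $\mathbb Z_p$-extensions ramified at one prime (Gillard [Gi] and Schneps [Sc], for $p\ge5$).
- For odd split $p$, Finis [Fi], Hida [Hi] and Hsieh [Hs] computed $\mu$-invariants of anticyclotomic Katz $p$-adic $L$-functions. These control class groups through the main conjecture, and we claim no novelty for $\mu(k_\infty/k)=0$ in that case.
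- For inert or ramified $p$, the equality $\mu(k_\infty/k)=0$ was known under special conditions. Examples are that the $p$-Hilbert class field lies in $k_\infty$, or that the class groups of the first layers are small [KW, Gr].
- For inert $p\nmid 6h_k$, Burungale, He, Kobayashi and Ota [BHKO] proved $\mu=0$ for Selmer groups of the self-dual Hecke characters attached to CM $\mathbb Q$-curves with good reduction at $p$. This does not include the trivial character, which governs the class groups of the $k_n$.
- Iwasawa [Iw] showed that $Fk_\infty/F$ can have $\mu>0$. If $F/k$ is cyclic of degree $p$ and ramified at $s$ nonsplit primes, his argument gives $\mu\ge s-1$. Hubbard and Washington [HW] proved equality in examples with $p=2,3$, and asked whether this bound is sharp.

### New results

**Theorem A.** *For every $k$ and every $p$,*
$$\mu(k_\infty/k)=0 .$$
*More generally, let $F/k$ be a finite abelian extension. Let $s$ be the number of nonsplit primes whose ramification index in $F/k$ is divisible by $p$.*

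1. *$\mu(Fk_\infty/F)=0$ if and only if $s\le1$.*
2. *If $[F:k]=p$ and $s\ge1$, then $\mu(Fk_\infty/F)=s-1$.*

So Iwasawa's construction is the only source of positive $\mu$ in these towers. Part (2) answers the question of [HW]. In particular, the exception suspected there for $p=2$ does not occur.

Theorem A rests on a result about arbitrary characters. Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$. Let $\psi:G_k\to\mathcal O^\times$ be continuous, with prime-to-$p$ conductor $\mathfrak f$. Let $S$ be the set of primes dividing $p\mathfrak f$, and $k_S$ the maximal extension of $k$ unramified outside $S$. Put $W=\mathcal O(\psi)\otimes\mathbb Q_p/\mathbb Z_p$. Let $X(\psi)$ be the Pontryagin dual of the strict Selmer group
$$\ker\Big(H^1(k_S/k_\infty,W)\to\prod_{w\mid p\mathfrak f}H^1(k_{\infty,w},W)\Big).$$

**Theorem B.** *For all $k$, $p$ and $\psi$, the module $X(\psi)$ is finitely generated over $\mathbb Z_p$.*

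**Theorem C.** *Let $F/k$ be a finite abelian extension. Let $\Sigma$ be a finite set of primes of $k$ containing those above $p$ and those ramified in $F$.*

1. *The module $\mathbf H^2=\varprojlim_{L\subset F\tilde k}H^2(k_\Sigma/L,\mathbb Z_p(1))$ is killed by an element of $\mathbb Z_p[[\mathrm{Gal}(F\tilde k/F)]]$ not divisible by $p$. So is the unramified Iwasawa module of $F\tilde k$.*
2. *$\mu(FK/F)=0$ for all but finitely many $\mathbb Z_p$-extensions $K/k$.*

Johnson-Leung and Kings [JK] reduced the equivariant main conjecture for imaginary quadratic fields to the vanishing statement in (1). They obtained it for split $p\nmid6$ from Gillard's theorem. Theorem C supplies it for all $p$.

We prove nothing about $\lambda$. The capitulation conjecture of [Gr] therefore remains open, but only its $\lambda$-part is left.

### Method

Modulo a nonsplit prime, elliptic units become values of modular units at supersingular points. Their discrete logarithms define a measure $\vartheta$ on $\Gamma$, and the main point is that $\vartheta\ne0$ (Theorem 2.2).

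The measure is a finite sum of pieces invariant under pairwise incommensurable lattices in $\mathrm{SL}_2(\mathbb Q_p)$. We separate the pieces with Ratner's theorem, following Vatsal [Va] and Cornut [Co]. If $\vartheta=0$, an argument modelled on Ihara [Ih] makes a certain modular unit a perfect power. Its Fourier expansion rules this out. Logarithms of elliptic units at inert primes were studied for a different purpose in [DHRV].

## 2. Elliptic units modulo a nonsplit prime

### 2.1. Notation

Identify $\mathrm{Gal}(k^{\rm ab}/k)$ with $\mathcal C=\mathbb A_{k,f}^\times/k^\times$, so that uniformizers give arithmetic Frobenius elements. Let $\rho:\mathcal C\to\Gamma$ be the projection. For a rational prime $q$, put $k_q=k\otimes\mathbb Q_q$ and $\mathfrak o_q=\mathfrak o\otimes\mathbb Z_q$. Local components of $\psi$ are written $\psi_q$ or $\psi_v$.

Fix $\psi$. For nonsplit $v\mid\mathfrak f$ put $m_v=\min_{x\in k_v^\times}\operatorname{ord}_\varpi(\psi_v(x)-1)$. Set
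$$m=\sum_v m_v,\qquad A=\mathcal O/\varpi^{m+1},$$
and let $p^e$ be the characteristic of $A$. If $\psi$ has finite order prime to $p$, then $m=0$.

Call a nonsplit prime $\mathfrak l\nmid\mathfrak f$ *admissible* if $\mathrm N\mathfrak l\equiv1\pmod{p^e}$ and $\psi(\mathrm{Fr}_{\mathfrak l})=1$ in $A$. Such primes exist: for large $r$, any prime $\ell\equiv-1\pmod{Dp^r\,\mathrm N\mathfrak f}$ is inert and admissible.

Fix any admissible $\mathfrak l$, of residue characteristic $\ell$, and a place $\mathfrak L$ of $\overline{\mathbb Q}$ above it. Fix also a rational prime $a\nmid6p\ell\,\mathrm N\mathfrak f$ that splits in $k$, and a prime $\mathfrak a\mid a$.

### 2.2. The theta distribution

**Lemma 2.1.** *Let $E$ be an elliptic curve over a scheme, and $C$ a finite locally free subgroup of order $a$. There is a unique unit $\theta_{E,C}$ on $E\setminus C$ with divisor $a(0)-C$ that is fixed by the norm maps $[n]_*$ for $n$ prime to $a$. It commutes with base change. Moreover $\phi_*\theta_{E,C}=\theta_{E',\phi C}$ for every isogeny $\phi:E\to E'$ of degree prime to $a$.*

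*Proof.* We follow [Ka, §1.10]. The class of the divisor in $\mathrm{Pic}^0$ is fixed by $[2]_*$, which is multiplication by $2$. So locally on the base it is the divisor of a function $f$. Write $[n]_*f=u_nf$. Since the norm maps commute, $u_n^{j^2-1}=u_j^{n^2-1}$. Hence $u_2^{-3}u_3f$ has the required properties. The ratio $c$ of two solutions satisfies $c^3=c^8=1$, so $c=1$. Uniqueness gives the remaining assertions. ∎

Let $\mathbb V$ be the ring of finite adeles of $k$ away from $a\ell$, and $\hat{\mathfrak o}$ its subring of integral elements. Put $\mathbb V^\circ=\{v\in\mathbb V:v_p\ne0\}$.

A *frame* over an algebraically closed field of characteristic $0$ or $\ell$ is a triple $\xi=(E,C,\eta)$, taken up to quasi-isogeny prime to $a\ell$. Here $\eta$ is a $\hat{\mathbb Z}$-linear isomorphism from $\mathbb V$ to the rational Tate module of $E$ away from $a\ell$.

For a compact open subgroup $L\subset\mathbb V$, there is a representative $(E_L,C_L,\eta)$ of $\xi$ with integral Tate module $\eta(L)$. Then $\eta$ identifies $\mathbb V/L$ with the prime-to-$a\ell$ torsion of $E_L$. For $v+L\subset\mathbb V^\circ$ put
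$$\Theta_\xi(v+L)=\theta_{E_L,C_L}(\eta v).$$
By Lemma 2.1, $\Theta_\xi$ extends to all compact open $Y\subset\mathbb V^\circ$, turning disjoint unions into products, and $\Theta_\xi(-Y)=\Theta_\xi(Y)$. For a linear automorphism $g$ of $\mathbb V$, put $\xi g=(E,C,\eta g)$. Then $\Theta_{\xi g}(Y)=\Theta_\xi(gY)$.

Let $\Phi:\mathbb V^\circ\to\mathbb Z$ be even, locally constant and compactly supported. For any sufficiently small $L$, put
$$\Theta^+_\xi(\Phi)=\prod_{v\in(\mathbb V/L)/\pm1}\Theta_\xi(v+L)^{\Phi(v)} .$$
This is independent of $L$, and $\Theta_\xi^+(1_Y+1_{-Y})=\Theta_\xi(Y)$. We write $(g\Phi)(v)=\Phi(g^{-1}v)$.

### 2.3. The measure $\vartheta$

Let $\xi_0$ be the frame over $\overline{\mathbb Q}$ given by $E=\mathbb C/\mathfrak o$, $C=\mathfrak a^{-1}/\mathfrak o$ and the natural $\eta$. Write $\Theta=\Theta_{\xi_0}$. The main theorem of complex multiplication [Sh, Theorem 5.4] shows that $\Theta$ takes values in $k^{\rm ab}$, and that
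$$\Theta(Y)^{s}=\Theta(s^{-1}Y)\tag{2.1}$$
for every idele $s$ that is a unit at $a\ell$.

For an ideal $\mathfrak m$ prime to $a\ell$ and divisible by $p^2$, let $U_{\mathfrak m}$ be the group of unit ideles congruent to $1$ modulo $\mathfrak m$. Note that $U_{\mathfrak m}\cap k^\times=1$. The elliptic unit
$$z_{\mathfrak m}=\Theta(1+\mathfrak m\hat{\mathfrak o})$$
lies in the ray class field $k(\mathfrak m)$. It is a unit outside $p$: there $E_L$ has good reduction, and a point of order divisible by $p$ cannot specialize into $C_L$. For a prime $\mathfrak q\nmid a\ell$, (2.1) and multiplicativity give
$$N_{k(\mathfrak{mq})/k(\mathfrak m)}z_{\mathfrak{mq}}=\begin{cases}z_{\mathfrak m}&\mathfrak q\mid\mathfrak m,\\ z_{\mathfrak m}^{1-\mathrm{Fr}_{\mathfrak q}^{-1}}&\mathfrak q\nmid\mathfrak m.\end{cases}\tag{2.2}$$

For $\mathfrak m=\mathfrak fp^n$ and $f:\mathcal C/U_{\mathfrak m}\to\mathbb Z$, put
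$$z(f)=\prod_{s\in\mathcal C/U_{\mathfrak m}}\big(z_{\mathfrak m}^{s^{-1}}\big)^{f(s)}.$$
By (2.2), this does not change when $n$ increases. If $f$ is invariant under translation by $\mathrm{Fr}_{\mathfrak l}$, then $z(f)\bmod\mathfrak L$ lies in $\mathfrak o/\mathfrak l$.

Fix $\omega\in(\mathfrak o/\mathfrak l)^\times$ of order $p^e$. For $Q\in\{\mathrm N\mathfrak l,\ell^2\}$, define $\log_Q:\mathbb F_Q^\times\to\mathbb Z/p^e$ by $y^{(Q-1)/p^e}=\omega^{\log_Qy}$. Put
$$\mathcal L(f)=\log_{\mathrm N\mathfrak l}\big(z(f)\bmod\mathfrak L\big),$$
and extend $\mathcal L$ linearly to $A$-valued $\mathrm{Fr}_{\mathfrak l}$-invariant functions. Since $\rho(\mathrm{Fr}_{\mathfrak l})=1$ and $\psi(\mathrm{Fr}_{\mathfrak l})=1$ in $A$, the formula
$$\vartheta(\Omega)=\mathcal L\big(\psi\cdot1_{\rho^{-1}\Omega}\big)\qquad(\Omega\subset\Gamma\text{ compact open})$$
defines a measure $\vartheta=\vartheta_\psi\in A[[\Gamma]]$.

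**Theorem 2.2.** *For every $\psi$ and every admissible $\mathfrak l$, we have $\vartheta\ne0$.*

The proof occupies §§3–5.

## 3. Modular units at supersingular points

Let $\bar\xi=(\bar E,\bar C,\bar\eta)$ be the reduction of $\xi_0$ at $\mathfrak L$. Then $\Theta_{\bar\xi}$ is the reduction of $\Theta$. The curve $\bar E$ is supersingular, so $B=\mathrm{End}(\bar E)\otimes\mathbb Q$ is the quaternion algebra ramified at $\ell$ and $\infty$. It contains $k$, and its action on $\mathbb V$ extends that of $k$. Let $B^1$ be its norm-one group, and put
$$G=B^1(\mathbb Q_p)=\mathrm{SL}_{\mathbb Q_p}(k_p)\cong\mathrm{SL}_2(\mathbb Q_p).$$

Call a function on $\mathbb V^\circ$ *good* if it is locally constant, compactly supported, and invariant under multiplication by $-1$ and by $\ell$.

On a supersingular curve, the $\ell^2$-Frobenius is $[\ell]$ followed by an isomorphism. Hence $\Theta_{\bar\xi}(Y)^{\ell^2}=\Theta_{\bar\xi}(\ell Y)$. For good integer-valued $\Phi$ we may therefore put
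$$\mathcal M(\Phi)=\log_{\ell^2}\Theta^+_{\bar\xi}(\Phi).$$
Extend $\mathcal M$ linearly to good $A$-valued functions.

**Proposition 3.1.** *Let $M$ be prime to $a\ell$ and divisible by $p^2$. Let $\Phi$ be a good $A$-valued function, supported on $\{v\in\hat{\mathfrak o}:v_p\in\mathfrak o_p^\times\}$ and invariant under translation by $M\hat{\mathfrak o}$. Suppose that $\mathcal M(g\Phi)$ is independent of $g\in G$.*

*Let $e_1,e_2$ be any basis of $\mathfrak o/M$, and $\zeta$ a primitive $M$-th root of unity. Then for all $n\ge1$ prime to $a\ell$,*
$$b_n:=\sum_{x\mid n}x\sum_{y\bmod M}\Phi(xe_1+ye_2)\otimes\zeta^{yn/x}=0\quad\text{in }A\otimes_{\mathbb Z}\mathbb Z[\zeta].$$

*Proof.* Additive maps $A\to\mathbb Z/p^e$ separate points. Compose $\Phi$ with such a map and lift the values to $\{0,\dots,p^e-1\}$. We may thus assume that $\Phi$ is integer-valued, and must show that $p^e\mid b_n$. By Galois conjugation, it suffices to treat one $\zeta$.

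*Step 1: a modular unit.* Let $\mathcal Y/\mathbb Z_{(\ell)}$ be the fine moduli scheme of triples $(E,C,\alpha)$, where $\alpha:\mathfrak o/M\to E[M]$ is a group isomorphism. On $\mathcal Y$ we have the unit
$$u(E,C,\alpha)=\prod_{v\in(\mathfrak o/M)/\pm1}\theta_{E,C}(\alpha v)^{\Phi(v)} .$$
It satisfies $u(E,C,\ell\alpha)=u(E,C,\alpha)$. For $g\in G$, the frame $\bar\xi g$ and the lattice $L=M\hat{\mathfrak o}$ give a supersingular point $y_g\in\mathcal Y(\overline{\mathbb F}_\ell)$, and $u(y_g)=\Theta^+_{\bar\xi}(g\Phi)$.

Let $\mathcal Y^0$ be the component of $\mathcal Y_{\overline{\mathbb F}_\ell}$ containing $y_1$. We claim that every supersingular point of $\mathcal Y^0$ is some $y_g$.

The supersingular points of $\mathcal Y$ form the set $B_{(\ell)}^\times\backslash B^\times(\mathbb A_f^{\ell})/K$. Here $K$ is the level group, and $B^\times_{(\ell)}$ consists of the elements whose reduced norm is an $\ell$-adic unit. Through the Weil pairing, the components correspond to the classes of the reduced norm. Every positive rational number is a reduced norm from $B$. So the points on $\mathcal Y^0$ have representatives in $B^1(\mathbb A_f^\ell)$. By strong approximation they have representatives in $G$. This proves the claim.

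The hypothesis now says that $u^{(\ell^2-1)/p^e}$ takes a single value $\epsilon$ on the supersingular points of $\mathcal Y^0$. Clearly $\epsilon^{p^e}=1$.

*Step 2: extracting a root.* Add to the moduli problem an isogeny $\phi:E\to E'$ of degree $\ell$. Over the Witt ring of $\overline{\mathbb F}_\ell$, let $\mathcal X$ be the component of the compactified moduli scheme lying over $\mathcal Y^0$.

By [DR, V.1 and VI.6], $\mathcal X$ is proper and flat, and its cusps are disjoint sections in the smooth locus. Its special fibre $\mathcal X_0$ consists of two smooth curves crossing transversally at the supersingular points. On the first, $\phi$ is Frobenius. On the second, $\phi$ is Verschiebung.

Consider the following unit on the complement of the cusps:
$$w=u(E',\phi C,\phi\alpha)^{\ell}\big/u(E,C,\alpha).$$
On the first curve, which compactifies $\mathcal Y^0$, we have $w=u^{\ell^2-1}$. On the second, at the point $(E^{(\ell)},C^{(\ell)},\alpha^{(\ell)},V)$, we have
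$$w=u(E,C,\ell\alpha)^\ell/u(E,C,\alpha)^\ell=1.$$
By Step 1, the functions $u^{(\ell^2-1)/p^e}$ and $\epsilon$ agree at the crossings. They glue to a $p^e$-th root of $w$ on $\mathcal X_0$ minus the cusps.

It follows that $\operatorname{div}(w)=p^e\mathcal E$ for a cuspidal divisor $\mathcal E$ on $\mathcal X$ whose restriction to $\mathcal X_0$ is principal. Since $p\ne\ell$, Kummer theory and proper base change give
$$\mathrm{Pic}(\mathcal X)[p^e]=H^1(\mathcal X,\mu_{p^e})\cong H^1(\mathcal X_0,\mu_{p^e})=\mathrm{Pic}(\mathcal X_0)[p^e].$$
So $\mathcal E$ is principal. After extending scalars to $\mathbb C$, we get $w=w_1^{p^e}$ for a modular unit $w_1$ of level $Ma\ell$.

*Step 3: the Fourier expansion.* Put $\gamma_Q(t)=\prod_{j\ge0}(1-Q^jt)\prod_{j\ge1}(1-Q^j/t)$. On the Tate curve $\mathbb G_m/Q^{\mathbb Z}$,
$$\theta_{E,\mu_a}(t)=\gamma_Q(t)^a/\gamma_{Q^a}(t^a).$$
Indeed, the right side is $Q$-periodic and has the correct divisor. It is fixed by $[n]_*$ because $\prod_{0\le i,j<n}\gamma_Q(\zeta_n^iQ^{j/n}t^{1/n})=\gamma_Q(t)$.

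Take $Q=Z^M$, $C=\mu_a$, $\alpha(xe_1+ye_2)=Z^x\zeta^y$ and $\phi(t)=t^\ell$. For a suitable $\zeta$, this cusp lies on $\mathcal X$. Put
$$P(Z,\zeta)=\prod_{x\ge1}\ \prod_{y\bmod M}(1-Z^x\zeta^y)^{\Phi(xe_1+ye_2)} .$$
Up to a constant and a power of $Z$, the expansion of $u$ is $P(Z,\zeta)^a/P(Z^a,\zeta^a)$. In the same sense, the expansion of $w$ is
$$w^*=\frac{P(Z^a,\zeta^a)}{P(Z,\zeta)^a}\left(\frac{P(Z^\ell,\zeta^\ell)^a}{P(Z^{a\ell},\zeta^{a\ell})}\right)^{\ell}\in1+Z\,\mathbb Z[\zeta][[Z]].$$

The normalized expansion $w_1^*$ of $w_1$ is the $p^e$-th root of $w^*$ in $1+Z\,\mathbb Q(\zeta)[[Z]]$. It has bounded denominators by [Sh, Theorem 3.52], since $w_1$ times a power of the discriminant form is a cusp form. By Gauss's lemma, $w_1^*$ is integral. Hence $Z\frac{d}{dZ}\log w^*$ is divisible by $p^e$. For $n$ prime to $a\ell$, its $n$-th coefficient is $ab_n$. ∎

## 4. Separating the pieces of $\vartheta$

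### 4.1. Unfolding

Put $U=\prod_{q\ne p}\mathfrak o_q^\times$ and $H_n=\mathbb Z_p^\times+p^n\mathfrak o_p$. Choose a uniformizer $\pi_q$ of $k_q$ for each $q\mid D$ with $q\ne p$. Let $\Pi$ be the set of squarefree products of these ideles.

Let $J$ be the group of ideles $s$ with $s_p\in\mathbb Q_p^\times$ whose ideal is stable under complex conjugation. Then
$$J=\mathbb Q^\times\,\Pi\,U\,\mathbb Z_p^\times,\qquad J\cap k^\times=\mathbb Q^\times .$$
For $s\in J$ we have $\rho(s)^2=\rho(s/\bar s)\in\rho(U)=1$. So $\rho(J)=1$.

The group $\mathfrak o_p^\times/\mathbb Z_p^\times$ is a one-dimensional $p$-adic Lie group with open image in $\Gamma$. Hence $H_n\cap\ker\rho=\mathbb Z_p^\times$ for large $n$. Since $k^\times JH_n$ has finite index in the ideles, $k^\times J$ has finite index $h$ in $\ker\rho$. Choose coset representatives $t_1=1,t_2,\dots,t_h$ with trivial components at $a\ell$. Then
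$$t_{i,p}\,t_{j,p}^{-1}\notin k^\times\mathbb Q_p^\times\qquad(i\ne j).\tag{4.1}$$
To see this, suppose $t\in\ker\rho$ has $t_p\in\mathbb Q_p^\times$. Write $t^h=\beta s$ with $\beta\in k^\times$ and $s\in J$. The $p$-components show that $\beta\in\mathbb Q^\times$. So $t^h\in J$, and therefore $t\in J$.

For $v\nmid pa\ell$, put $\Phi_v^0=\psi_v1_{\mathfrak o_v^\times}$ if $v\mid\mathfrak f$, and $\Phi_v^0=1_{\mathfrak o_v}$ otherwise. Put $\Phi_q^0=\bigotimes_{v\mid q}\Phi_v^0$, and
$$\Phi_q(x)=\begin{cases}\Phi^0_q(x)&q\nmid D,\\ \Phi_q^0(x)+\psi_q(\pi_q)\Phi_q^0(x/\pi_q)&q\mid D,\end{cases}\qquad\Phi^p=\bigotimes_{q\nmid pa\ell}\Phi_q .$$
Note that $\Phi_q(cx)=\psi_q(c)\Phi_q(x)$ for $c\in\mathbb Z_q^\times$.

Let $\mathcal D$ be the module of locally constant, compactly supported functions $\varphi:k_p\setminus\{0\}\to A$ with $\varphi(cx)=\psi_p(c)\varphi(x)$ for $c\in\mathbb Z_p^\times$. It is stable under $\mathrm{GL}_{\mathbb Q_p}(k_p)$.

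Multiplication by $-1$ or $\ell$ on $\mathbb V$ is induced by an idele in $\hat{\mathbb Z}^\times$ whose class in each $\mathcal C/U_{\mathfrak m}$ is a power of $\mathrm{Fr}_{\mathfrak l}$. So $\Phi^p\otimes\varphi$ is good for every $\varphi\in\mathcal D$. Define $\nu_i\in\mathcal D^*=\mathrm{Hom}_A(\mathcal D,A)$ by
$$\nu_i(\varphi)=\psi(t_i)\,\mathcal M\big(t_i(\Phi^p\otimes\varphi)\big).$$

**Lemma 4.1.** *If $n$ is large and $Y$ is a coset of $H_n$ in $k_p^\times$, then $\vartheta(\rho(Y))=\sum_i\nu_i(\psi_p1_Y)$.*

*Proof.* The map $(i,\pi,u)\mapsto t_i\pi u$ sends $\{1,\dots,h\}\times\Pi\times(U\times Y)$ onto $\rho^{-1}\rho(Y)\subset\mathcal C$. Its fibres are the pairs $(i,\pi,\pm u)$. Indeed, suppose two triples have the same image. Applying $\rho$ gives $u_p/u'_p\in\mathbb Z_p^\times$, so $i=i'$. Then $J\cap k^\times=\mathbb Q^\times$ gives $\pi=\pi'$ and $u=\pm u'$.

Take $\mathfrak m=\mathfrak fp^{n'}$ with $n'$ large. Let $f:\mathcal C/U_{\mathfrak m}\to\mathbb Z$ be $\mathrm{Fr}_{\mathfrak l}$-invariant and supported on $\rho^{-1}\rho(Y)$. Let $\Pi'\subset\Pi$ consist of the products not involving $\ell$, and put
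$$\Phi_{f,i}=\sum_{\pi\in\Pi'}\ \sum_{u\in(U\times Y)/U_{\mathfrak m}}f(t_i\pi u)\,1_{\pi u(1+\mathfrak m\hat{\mathfrak o})}.$$
These functions are good. By (2.1), the triples with $\pi\in\Pi'$ contribute $z'=\prod_i\Theta^+(t_i\Phi_{f,i})$ to $z(f)$.

If $\ell$ is inert, then $z(f)=z'$. If $\ell\mid D$, then $z(f)=z'^{\,1+\mathrm{Fr}_{\mathfrak l}^{-1}}\equiv z'^{\,1+\ell}\pmod{\mathfrak L}$, and $\log_\ell(y^{1+\ell})=\log_{\ell^2}y$ for $y\in\mathbb F_{\ell^2}^\times$. In both cases
$$\mathcal L(f)=\sum_i\mathcal M(t_i\Phi_{f,i}).$$
By linearity this holds for $A$-valued $f$. For $f=\psi1_{\rho^{-1}\rho(Y)}$ we have $\Phi_{f,i}=\psi(t_i)\,\Phi^p\otimes\psi_p1_Y$. ∎

### 4.2. Applying Ratner's theorem

The next lemma is the form of Ratner's theorem used in [Va, Co].

**Lemma 4.2.** *Let $\Xi_1,\dots,\Xi_h$ be pairwise incommensurable cocompact lattices in $G$. Then $\operatorname{diag}(G)\cdot\prod\Xi_i$ is dense in $G^h$.*

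*Proof.* The group $\operatorname{diag}(G)$ is generated by one-parameter unipotent subgroups. By [Ra, Theorem 2], the closure of its orbit through the base point of $\prod G/\Xi_i$ is the orbit of a closed subgroup $H\supset\operatorname{diag}(G)$.

The proper normal subgroups of $G$ lie in $\{\pm1\}$. So the projection of $H$ to two factors $i\ne j$ is either $G^2$ or contained in $\{(g,\pm g)\}$. In the second case, the diagonal orbit in $G/{\pm\Xi_i}\times G/{\pm\Xi_j}$ is compact. Then $\pm\Xi_i\cap\pm\Xi_j$ is cocompact, contrary to hypothesis.

Thus $H$ surjects onto every pair of factors. Since $G$ is perfect, iterated commutators show that $H$ contains each factor. ∎

**Proposition 4.3.** *If $\vartheta=0$, then $\nu_1$ is $G$-invariant.*

*Proof.* Choose a compact open subgroup $K^p\subset B^1(\mathbb A_f^p)$ that preserves $T_a\bar E$, $\bar C$ and all the functions $t_i\Phi^p$. Since $B$ is definite, $\Xi=B^1(\mathbb Q)\cap K^p$ is a cocompact lattice in $G$. Each $b\in\Xi$ is a quasi-isogeny prime to $a\ell$ preserving $\bar C$, so $\bar\xi b=\bar\xi$. Hence $\nu_i$ is invariant under $\Xi_i=t_{i,p}^{-1}\Xi\,t_{i,p}$.

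The $\Xi_i$ are pairwise incommensurable. Otherwise $t=t_{i,p}t_{j,p}^{-1}$ commensurates $\Xi$ for some $i\ne j$. Subgroups of finite index in $\Xi$ are Zariski dense, so they span $B$ over $\mathbb Q$. Thus $t$ normalizes $B$. By Skolem–Noether, $t=bc$ with $b\in B^\times$ and $c\in\mathbb Q_p^\times$. Then $b$ commutes with $k$, so $b\in k^\times$. This contradicts (4.1).

Every $\nu\in\mathcal D^*$ has a support in the projective line $(k_p\setminus\{0\})/\mathbb Q_p^\times$. It is the smallest closed set such that $\nu$ kills all functions supported over its complement. Give $\mathcal D^*$ the topology of pointwise convergence. The elements whose support has at most two points form a $G$-stable subset $\mathcal D_2^*$. This subset is closed. Indeed, $\nu\notin\mathcal D_2^*$ means that $\nu$ is nonzero on three functions supported over disjoint compact open sets.

Suppose $\vartheta=0$. By Lemma 4.1, $\sum\nu_i$ kills every $\varphi\in\mathcal D$ supported in $k_p^\times$. The complement of $k_p^\times$ is $\{0\}$ or a union of two lines, so $\sum\nu_i\in\mathcal D_2^*$. The map $(g_i)\mapsto\sum g_i\nu_i$ is continuous and right invariant under $\prod\Xi_i$. By Lemma 4.2, all its values lie in $\mathcal D_2^*$. Subtracting two of them, we find that $g\nu_1-\nu_1$ has finite support for every $g\in G$.

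Now let $g\in B^1(\mathbb Q)$. Then $g\nu_1-\nu_1$ is invariant under $\Xi\cap g\Xi g^{-1}$. This group has finite index in $\Xi$, so it is Zariski dense and has no finite orbit on the projective line. The support of $g\nu_1-\nu_1$ is therefore empty, and $g\nu_1=\nu_1$. Since $B^1(\mathbb Q)$ is dense in $G$, the proposition follows. ∎

## 5. Proof of Theorem 2.2

Choose $r\ge2$ such that $\psi_p=1$ in $A$ on $1+p^r\mathfrak o_p$. Put $\Phi_p=\psi_p1_{H_r}\in\mathcal D$ and $\Phi=\Phi^p\otimes\Phi_p$.

Let $n_p=r$. For each $q\ne p,\ell$ dividing $D\,\mathrm N\mathfrak f$, let $n_q\ge1$ be least such that the $\mathcal O$-valued function $\Phi_q$ is invariant under translation by $q^{n_q}\mathfrak o_q$. Put $M=\prod q^{n_q}$.

If $\vartheta=0$, then by Proposition 4.3 the function $\Phi$ satisfies the hypotheses of Proposition 3.1. It therefore suffices to find a basis $e_1,e_2$ and an $n$ prime to $a\ell$ with $b_n\ne0$.

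Put $m_q=m_v$ if $q$ lies below a nonsplit $v\mid\mathfrak f$, and $m_q=0$ otherwise. Call $q$ *exceptional* if it is inert, divides $\mathrm N\mathfrak f$, and $\psi_q\equiv1\pmod{\varpi^{m_q+1}}$ on $\mathfrak o_q^\times$. For exceptional $q$ we have $n_q=1$ and $\operatorname{ord}_\varpi(\psi_q(q)-1)=m_q$. Let $n$ be the product of the exceptional primes.

**Lemma 5.1.** *For each non-exceptional $q\mid M$, there is a $\mathbb Z_q$-basis $e_1,e_2$ of $\mathfrak o_q$ with*
$$\Phi_q(e_1+q^{n_q-1}e_2)\not\equiv\Phi_q(e_1)\pmod{\varpi^{m_q+1}}.$$

*Proof.* Call the elements of $\mathfrak o_q\setminus q\mathfrak o_q$ primitive. It suffices to find primitive $x$ and $x'=x+q^{n_q-1}y$, with $y\in\mathfrak o_q$, at which $\Phi_q$ has incongruent values. Indeed, if $(x,y)$ is a basis, we are done. Otherwise choose a basis $(x,y')$. Then $(x',y'-y)$ is also a basis, and one of these two works.

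There are five cases.

- If $q=p$, take $x=1$ and $x'\in(1+p^{r-1}\mathfrak o_p)\setminus H_r$.
- Suppose $q\ne p$ and $n_q\ge2$. Then $\psi_q$ is ramified, and the support of $\Phi_q$ is a union of primitive classes modulo $q$. By minimality of $n_q$, there are $x\equiv x'\pmod{q^{n_q-1}}$ in the support with different values. The ratio of these values is a nontrivial root of unity of $q$-power order. So their difference is a unit.
- If $n_q=1$ and $q$ splits, take $x=1$ and let $x'$ be the nonzero idempotent vanishing at a prime dividing $\mathfrak f$. The values are $1$ and $0$.
- If $n_q=1$, $q\mid D$ and $\psi_q$ is unramified, take $x=1$ and $x'=\pi_q$. The values differ by the unit $\psi_q(\pi_q)$.
- Suppose $n_q=1$ and $q$ lies below a nonsplit $v\mid\mathfrak f$. Then $\Phi_q=\psi_q$ on primitive elements. Take $x=1$. If $q$ is inert, a suitable $x'$ exists because $q$ is not exceptional. If $q\mid D$, it exists because the primitive elements generate $k_q^\times$. ∎

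Choose these bases, and arbitrary bases at the exceptional primes. Together they give a basis of $\mathfrak o/M$. Write $\zeta=\prod\zeta_q$ with $\zeta_q$ of order $q^{n_q}$. Then $A\otimes\mathbb Z[\zeta]$ is the tensor product over $A$ of the free modules $A\otimes\mathbb Z[\zeta_q]$. Put
$$\tau_q=\sum_{y\bmod q^{n_q}}\Phi_q(e_1+ye_2)\otimes\zeta_q^{ny},\qquad \tau'_q=\sum_{y\bmod q}\Phi_q(ye_2)\otimes\zeta_q^{ny/q}\quad(q\mid n).$$

For $x\mid n$, the inner sum defining $b_n$ is a tensor product of local sums. If $q\nmid x$, the substitution $y\mapsto xy$ shows that the local sum is $\psi_q(x)\tau_q$. If $q\mid x$, the substitution $y\mapsto(x/q)y$ shows that it is $\psi_q(x/q)\tau_q'$. Moreover $\prod_{q\mid M}\psi_q(x)=1$, since $\psi$ is trivial on $k^\times$ and unramified outside $M$. Therefore
$$b_n=\bigotimes_{q\mid M,\ q\nmid n}\tau_q\ \otimes\ \bigotimes_{q\mid n}\big(\tau_q+q\,\psi_q(q)^{-1}\tau'_q\big).$$

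We claim that the factor at $q$ is nonzero modulo $\varpi^{m_q+1}$.

Suppose $q\nmid n$. Over any coefficient ring, a sum $\sum_yf(y)\otimes\zeta_q^{ny}$ vanishes exactly when $f$ has period $q^{n_q-1}$. This follows from the shape of the $q^{n_q}$-th cyclotomic polynomial. So Lemma 5.1 gives the claim.

Suppose $q\mid n$. Then $\tau_q\equiv q$ and $\tau_q'\equiv-1$ modulo $\varpi^{m_q+1}$. So the factor is congruent to $q(1-\psi_q(q)^{-1})$, which has valuation $m_q$.

Thus each factor has a coordinate of valuation at most $m_q$. Hence $b_n$ has a coordinate of valuation at most $\sum m_q=m$, and $b_n\ne0$. This proves Theorem 2.2. ∎

## 6. Proofs of Theorems B and C

Put $\tilde\Lambda=\mathcal O[[\mathrm{Gal}(\tilde k/k)]]$ and $\Lambda=\mathcal O[[\Gamma]]$. Let $\mathfrak P$ be the kernel of $\tilde\Lambda\to\Lambda/\varpi$. Then $\tilde R=\tilde\Lambda_{\mathfrak P}$ is a two-dimensional regular local ring. The discrete valuation ring $R=\Lambda_{(\varpi)}$ is a quotient of it.

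Define $\Psi:G_k\to\tilde\Lambda^\times$ by $\Psi(g)=\psi(g)[g]$. For a $\tilde\Lambda$-algebra $\mathcal R$, let $H^i(\mathcal R)$ be the cohomology of
$$R\Gamma\big(k_S/k,\tilde\Lambda(\Psi^{-1})(1)\big)\otimes^{\mathbf L}_{\tilde\Lambda}\mathcal R .$$

We use the following standard facts [Ne, Chapters 4, 5 and 8]. They also hold for $p=2$, because $k$ is totally imaginary.

- The complex is perfect, of amplitude $[0,2]$ and Euler characteristic $-1$.
- For $\mathcal R=\tilde\Lambda$ or $\Lambda$, it computes the Iwasawa cohomology of $T=\mathcal O(\psi^{-1})(1)$ over $\tilde k$ or $k_\infty$.
- Let $\tilde X$ be the analogue of $X(\psi)$ over $\tilde k$. Let $I_v\subset\tilde\Lambda$ be generated by the $\Psi(g)-1$ for $g\in G_{k_v}$. Poitou–Tate and local duality give exact sequences
$$0\to\tilde X\to H^2(\tilde\Lambda)\to\bigoplus_{v\in S}\tilde\Lambda/I_v,\tag{6.1}$$
$$0\to X(\psi)\to H^2(\Lambda)\to\bigoplus_{v\in S}\Lambda/I_v\Lambda\to H^0(k_\infty,W)^\vee.\tag{6.2}$$

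### The Euler system

Let $L/k$ be a finite extension inside the compositum of $\tilde k$ and the fields $k(\mathfrak q)$, for primes $\mathfrak q\nmid pa\ell\mathfrak f$. Let $\mathfrak r$ be the product of the primes not above $p$ that ramify in $L$. For $\mathfrak m=\mathfrak{fr}p^n$ with $n$ large, Kummer theory gives a class
$$\mathrm{cor}_{k(\mathfrak m)/L}(z_{\mathfrak m}\otimes1)\in H^1(L,T/\varpi^j).$$
By (2.2), the limits of these classes over $j$ form an Euler system for $T$ in the sense of [Ru, Definition 2.1.1]. Let $c\in H^1(\tilde\Lambda)$ be its limit over $L\subset\tilde k$.

**Rubin's theorem** [Ru, Theorems 2.3.2 and 2.3.3]. *If $c$ is not torsion, then $\tilde X$ is $\tilde\Lambda$-torsion, and its characteristic ideal contains $\varphi(c)$ for every $\varphi\in\mathrm{Hom}_{\tilde\Lambda}(H^1(\tilde\Lambda),\tilde\Lambda)$.*

There is no restriction on $p$. The hypotheses on $T$ hold with $\tau=1$, because $T$ has rank one. The hypotheses on the tower hold because $\mathrm{Gal}(\tilde k/k)\cong\mathbb Z_p^2$ and no finite prime splits completely in $\tilde k$.

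### Proof of Theorem B

The image of $\Psi$ in $A[[\Gamma]]$ is trivial on $G_{k_{\mathfrak l}}$. So localization at $\mathfrak l$, followed by $\log_{\mathrm N\mathfrak l}$, gives a $\Lambda$-linear map
$$H^1(\Lambda)\to H^1_{\rm ur}\big(k_{\mathfrak l},A[[\Gamma]](1)\big)\cong A[[\Gamma]].$$
It sends the image of $c$ to $\vartheta$. To check this at a finite level, let $L$ be the decomposition field of $\mathfrak l$ in $k(\mathfrak m)$, and put $z=N_{k(\mathfrak m)/L}z_{\mathfrak m}$. The restriction of $\mathrm{cor}_{L/k}(z\otimes1)$ to $L$ is $\sum_\sigma z^{\sigma^{-1}}\otimes\Psi(\sigma)$. Taking logarithms gives the definition of $\vartheta$.

The map $A[[\Gamma]]\to R/\varpi^{m+1}$ is injective. By Theorem 2.2, the image $c_R$ of $c$ in $H^1(R)$ therefore satisfies
$$c_R\notin\varpi^{m+1}H^1(R).\tag{6.3}$$

There is no $H^0$ over the residue field of $\tilde R$. So over $\tilde R$ our complex is represented by a map
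$$\partial:\tilde R^{d+1}\to\tilde R^d$$
in degrees $1$ and $2$. By (6.3), $c$ is a nonzero element of $\ker\partial$. It is thus not torsion, and Rubin's theorem applies.

Consider the local terms in (6.1). If $v\in S$ is finitely decomposed in $k_\infty$, then $I_v\not\subset\mathfrak P$. If $v\in S$ is nonsplit, then $I_v$ contains a nonzero constant, coming from inertia. It also contains an element prime to $\varpi$, coming from Frobenius. So the local terms are pseudo-null over $\tilde R$. Hence $\operatorname{coker}\partial$ is torsion, with the same characteristic ideal as $\tilde X_{\mathfrak P}$.

Let $\mathbf v\in\tilde R^{d+1}$ be the vector of signed maximal minors of $\partial$, and let $\delta$ be their greatest common divisor. Then $\delta$ generates the characteristic ideal of $\operatorname{coker}\partial$. Since $\tilde R$ is factorial, $\ker\partial$ is free on $\mathbf v/\delta$. Write $c=f\mathbf v/\delta$. Rubin's theorem, localized at $\mathfrak P$, gives $\delta\mid f$. Thus $c\in\tilde R\,\mathbf v$.

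Now specialize to $R$. All coordinates of $c_R$ lie in the Fitting ideal of $H^2(R)$. Since $H^1(R)$ is saturated in $R^{d+1}$, (6.3) implies
$$\operatorname{length}_RH^2(R)\le m.\tag{6.4}$$

Finally, localize (6.2) at $(\varpi)$. The last term vanishes, and so do the terms at finitely decomposed primes. A nonsplit $v\mid\mathfrak f$ contributes $R/\varpi^{m_v}$. So
$$\operatorname{length}_RH^2(R)=m+\operatorname{length}_R\big(X(\psi)\otimes_\Lambda R\big).$$
With (6.4), this gives $X(\psi)\otimes_\Lambda R=0$. By Weierstrass preparation, $X(\psi)$ is finitely generated over $\mathbb Z_p$. ∎

### Proof of Theorem C

(1) Let $\psi$ have order prime to $p$, so that $m=0$. By (6.4) and Nakayama's lemma, $H^2(\tilde R)=0$. Hence $H^2(\tilde\Lambda/\varpi)$ is torsion over $\tilde\Lambda/\varpi$. This remains true when $S$ is enlarged. Indeed, in the localization sequence a new prime $v$ contributes the torsion module $\tilde\Lambda/(\varpi,\Psi(\mathrm{Fr}_v)-1)$.

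Write $\mathrm{Gal}(F\tilde k/k)\cong\Delta\times\mathrm{Gal}(\tilde k/k)$ with $\Delta$ finite. For large $\mathcal O$, the module $(\mathcal O/\varpi)[\Delta]$ is a successive extension of characters of order prime to $p$. By Shapiro's lemma and the long exact sequence, $\mathbf H^2/p$ is torsion over $\mathbb F_p[[\mathrm{Gal}(\tilde k/k)]]$. This property does not depend on the chosen open subgroup isomorphic to $\mathbb Z_p^2$. The assertion for $\mathbf H^2$ follows.

By Kummer theory, the inverse limit of the $p$-parts of the $\Sigma$-class groups embeds in $\mathbf H^2$. The unramified Iwasawa module maps onto this limit, with kernel generated by the primes above $\Sigma$. Each of these primes has infinite decomposition group. So the kernel is killed by a finite product of elements $\gamma-1$ with $\gamma\neq1$.

(2) Let $f\in\mathbb F_p[[\mathrm{Gal}(F\tilde k/F)]]$ be nonzero and kill $\mathbf H^2/p$. Let $\gamma_K$ generate $\mathrm{Gal}(F\tilde k/FK)$. The elements $\gamma_K-1$ are pairwise non-associate primes, so only finitely many divide $f$. Discard those $K$. Discard also those $K$ in which a prime of $\Sigma$ splits completely; there is at most one for each prime.

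For the remaining $K$, the group $\mathbf H^2/(p,\gamma_K-1)$ is finite. For every layer $L$ of $FK/F$, it surjects onto $H^2(k_\Sigma/L,\mu_p)$, which contains $\mathrm{Cl}_\Sigma(L)/p$. The number of primes of $L$ above $\Sigma$ is bounded. So the $p$-rank of $\mathrm{Cl}(L)$ is bounded. ∎

## 7. Proof of Theorem A

For any number field $L\supset k$, write $L_n=Lk_n$. "Bounded" means bounded independently of $n$.

**Lemma 7.1.** *Let $F'/k$ be abelian of degree prime to $p$.*

(a) *The $p$-rank of $\mathrm{Cl}(F'_n)$ is bounded.*

(b) *Let $\mathfrak l$ be a nonsplit prime with $\mathrm N\mathfrak l\equiv1\pmod p$. Let $\kappa_w$ denote the residue field at a prime $w$ of $F_n'$. Then the map*
$$\mathfrak o_{F'_n}^\times\to\bigoplus_{w\mid\mathfrak l}\kappa_w^\times\otimes\mathbb F_p$$
*has cokernel of bounded dimension.*

*Proof.* Put $\Delta=\mathrm{Gal}(F'/k)$. Choose $\mathcal O$ containing the values of all characters $\psi$ of $\Delta$.

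(a) Let $X$ be the unramified Iwasawa module of $F'_\infty$. Since $p\nmid|\Delta|$, the group $\mathrm{Hom}_\Delta(X,W)$ consists of the everywhere unramified classes in $H^1(k_\infty,W)$. At a prime dividing $\mathfrak f$, inertia has no nonzero invariants on $W$, so unramified classes are locally trivial. Above $p$ there are finitely many primes, and at each the unramified classes form a cofinitely generated $\mathbb Z_p$-module. By Theorem B, each $\psi$-component of $X$ is therefore finitely generated over $\mathbb Z_p$. So $\mu=0$.

(b) Replacing $F'$ by the decomposition field of $\mathfrak l$ does not change the target, because the residue degrees are prime to $p$ and $\mathrm N\mathfrak l\equiv1\pmod p$. So assume that $\mathfrak l$ splits completely in $F'$. Then $\mathfrak l$ is admissible for every $\psi$, with $A=\mathcal O/\varpi$.

Put $\Gamma_n=\mathrm{Gal}(k_n/k)$. The equivariant map $\varepsilon\mapsto\sum_\sigma\log_{\mathrm N\mathfrak l}(\varepsilon^{\sigma^{-1}})\sigma$ identifies the target, tensored with $A$, with
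$$A[\Delta\times\Gamma_n]=\bigoplus_\psi A[\Gamma_n].$$
Let $F_\psi\subset F'$ be the field cut out by $\psi$. For large $j$, the norm of $z_{\mathfrak fp^{j}}$ to $F_\psi k_n$ is a unit outside $p$. The $\psi$-component of its image is $[F':F_\psi]\vartheta_\psi$.

So for the group of units outside $p$, the cokernel has dimension at most $\sum_\psi\dim_AA[[\Gamma]]/(\vartheta_\psi)$. This is finite by Theorem 2.2. Passing to units changes the dimension by at most the number of primes above $p$, which is bounded. ∎

Taking $F'=k$ in (a) proves that $\mu(k_\infty/k)=0$.

### If $s\le1$, then $\mu=0$

Let $F'$ be the maximal subextension of $F/k$ of degree prime to $p$. If $s=1$, let $\mathfrak l$ be the prime counted by $s$. Local class field theory gives $\mathrm N\mathfrak l\equiv1\pmod p$.

Let $\mathcal P_n$ be the Galois group over $F'_n$ of the $p$-Hilbert class field of $F_n$. It is a $p$-group. Apart from the primes above $\mathfrak l$, boundedly many primes of $F_n'$ ramify in this extension. Their inertia groups have order at most $[F:F']$.

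Divide $\mathcal P_n^{\rm ab}/p$ by these inertia groups. The quotient corresponds to an extension of $F_n'$ unramified outside $\mathfrak l$, and unramified everywhere if $s=0$. By class field theory and Lemma 7.1, it has bounded dimension.

So $\mathcal P_n$ has a bounded number of generators. By Schreier's inequality, so does its subgroup $\mathrm{Cl}(F_n)\otimes\mathbb Z_p$, whose index is at most $[F:F']$. Hence $\mu(F_\infty/F)=0$.

### If $s\ge2$, then $\mu>0$

This is Iwasawa's argument. Let $L/k$ be cyclic of $p$-power degree. Let $e_1\ge\dots\ge e_t$ be the ramification indices of the nonsplit primes ramified in $L$, and assume $t\geq1$. Let $E_n$ be the unit group of $k_n$. Chevalley's formula gives
$$\big|\mathrm{Cl}(L_n)^{\mathrm{Gal}(L_n/k_n)}\big|=\frac{|\mathrm{Cl}(k_n)|\,(e_1\cdots e_t)^{p^n}\,p^{O(1)}}{[E_n:E_n\cap N L_n^\times]}.\tag{7.1}$$

By Hasse's norm theorem, the local norm residue symbols embed $E_n/(E_n\cap NL_n^\times)$ in the product of the inertia groups. The factors above nonsplit primes are killed by $e_1$, and the other factors have bounded total order. Since $E_n$ has $p^n$ generators, the denominator of (7.1) is at most $e_1^{p^n}p^{O(1)}$. Therefore
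$$\operatorname{ord}_p|\mathrm{Cl}(L_n)|\ge p^n\operatorname{ord}_p(e_2\cdots e_t)-O(1).\tag{7.2}$$

Suppose $s\ge2$. A group is never the union of two proper subgroups. So some character of $\mathrm{Gal}(F/k)$ of $p$-power order is ramified at two nonsplit primes. Apply (7.2) to the field $L$ that it cuts out. The norm map $\mathrm{Cl}(F_n)\to\mathrm{Cl}(L_n)$ has bounded cokernel, so $\mu(F_\infty/F)>0$. This completes the proof of (1).

### Extensions of degree $p$

Let $P=\mathrm{Gal}(F/k)$ have order $p$, and let $s\ge1$. Write $\mathcal A_n$ for the $p$-class group of $F_n$.

Above a ramified nonsplit prime, a unit of $k_n$ is a local norm exactly when its residue is a $p$-th power. So Lemma 7.1(b), with $F'=k$, shows that the denominator of (7.1) for $L=F$ is $p^{p^n+O(1)}$. Since $\mu(k_\infty/k)=0$, we obtain
$$\operatorname{ord}_p|\mathcal A_n^P|=(s-1)p^n+O(n).\tag{7.3}$$

Let $\psi$ be a faithful character of $P$, with $\mathcal O=\mathbb Z_p[\mu_p]$. Let $\mathcal A'_n$ be the quotient of $\mathcal A_n$ by the classes of the primes above $S$, and put $X'=\varprojlim\mathcal A_n'$.

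The group $H^2(P,W)$ is finite. So a subgroup of finite index in $\mathrm{Hom}_P(X',W)$ comes by restriction from $H^1(k_S/k_\infty,W)$. Since $H^1(P,W)=0$, the local restriction maps from $k_\infty$ to $F_\infty$ are injective. These classes therefore lie in the strict Selmer group.

Let $\mathsf N=\sum_{\sigma\in P}\sigma$. The dual of $\mathrm{Hom}_P(X',W)$ is $X'/\mathsf NX'$. By Theorem B, it is finitely generated over $\mathbb Z_p$. As $X'$ surjects onto $\mathcal A'_n$ for large $n$, the groups $\mathcal A_n'/\mathsf N\mathcal A'_n$ have bounded rank. The groups $\mathsf N\mathcal A_n'$ also have bounded rank, because $\mathsf N$ factors through $\mathrm{Cl}(k_n)$. So $\mathcal A'_n$ has bounded rank.

The primes of $F_n$ above the nonsplit primes of $S$ are fixed by $P$. The other primes above $S$ are bounded in number. Hence $\mathcal A_n/\mathcal A_n^P$ has bounded rank.

In any $\mathbb Z_p$-extension, the exponent of the $n$-th $p$-class group is $p^{O(n)}$, by the structure theory of [Wa, §13.3]. So $\operatorname{ord}_p|\mathcal A_n/\mathcal A_n^P|=O(n)$. With (7.3), this gives $\mu(F_\infty/F)=s-1$. ∎
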